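# Unit equations and the digits of almost all powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a,b\ge2$ be multiplicatively independent integers. The base-$b$ digit sum of $a^n$ is expected to grow linearly in $n$, but the known lower bounds are powers of $\log n$, even for almost all $n$. We prove that it is $n^{1-o(1)}$ for almost all $n$. The same holds for the number of occurrences of each fixed block of digits, and for the digit sums of linear recurrences such as the Fibonacci numbers. As applications, we settle questions of Baker and of Chow and Yu on shrinking targets and the central limit theorem for Cantor measures.

## 1. Introduction

Throughout, $a,b\ge 2$ are multiplicatively independent integers, $\mathbb T=\mathbb R/\mathbb Z$, and $\|\cdot\|$ is the distance to $\mathbb Z$. If $|x|=\sum_{i\ge0}d_ib^i$ in base $b$, put $d_{-1}=0$ and
$$s_b(x)=\sum_i d_i,\qquad \Delta_b(x)=\#\{i\ge0:d_i\ne d_{i-1}\}.$$
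The number $\Delta_b(x)$ of digit changes is at most twice the number of non-zero digits, so $\Delta_b\le 2s_b$.

### 1.1 Digits of powers

It is an old problem to determine the growth of $s_b(a^n)$, for instance the decimal digit sum of $2^n$. The expected order is $n$. The following is known.

- Senge and Straus [SS] proved that $s_b(a^n)\to\infty$. Stewart [St] proved $s_b(a^n)\gg\log n/\log\log n$, and also treated recurrences with a dominant root. For some pairs, such as $(a,b)=(2,10)$, one has $s_b(a^n)\gg\log n$; see [Ra]. See [Ste, Bu2] for recent work on finer statistics.
- For almost all $n$, one can control the digits near the two ends of the expansion; see [La]. When $b$ is a prime not dividing $a$, exponential sums of Korobov's type reach about $(\log n)^{3/2}$ digits; see [KMS].

We know of no published lower bound exceeding a power of $\log n$, even for infinitely many $n$. We obtain the conjectured exponent for almost all $n$.

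An integer linear recurrence is *non-degenerate* if its minimal polynomial $P\in\mathbb Z[X]$ has $P(0)\neq0$ and no quotient of two distinct roots is a root of unity.

**Theorem 1.** *Let $(u_n)$ be a non-degenerate integer linear recurrence whose minimal polynomial $P$ has a root multiplicatively independent of $b$. For all $\varepsilon>0$ and $k,N\ge1$,*
$$\#\{0\le n<N:\Delta_b(u_n)\le k\}\ll_{P,b,\varepsilon}kN^{\varepsilon}.$$
*In particular, $s_b(u_n)\ge n^{1-\varepsilon}$ for all but $O(N^{1-\varepsilon/2})$ integers $n<N$, and $\log s_b(u_n)/\log n\to1$ along a set of density one.*

This applies to $u_n=ya^n$, uniformly in the integer $y\ne0$, and to the Fibonacci numbers in every base. For $k\le N$ the bound is optimal up to the factor $N^\varepsilon$, because $a^n$ has only $O(n)$ digits.

**Theorem 2.** *Let $\omega$ be a finite word over $\{0,\dots,b-1\}$ and let $\varepsilon>0$. For all $n$ outside a set of density zero, $\omega$ occurs at least $n^{1-\varepsilon}$ times in the base-$b$ expansion of $a^n$.*

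We do not prove linear growth, and we do not improve Stewart's bound for every individual $n$. Our constants are ineffective.

### 1.2 Cantor measures

Let $\mu$ be the law of $\sum_{j\ge1}\xi_jb^{-j}$, where the $\xi_j\in\{0,\dots,b-1\}$ are independent, identically distributed and non-constant. The middle-third Cantor measure is the basic example.

For that measure and monotone $\psi$, Velani conjectured a zero-one law: $\|2^nx\|<\psi(n)$ holds infinitely often for almost no or almost all $x$, according as $\sum\psi(n)$ converges or diverges [ACY]. Baker [Ba] conjectured a version for general shrinking targets without monotonicity; see also [DLWW].

Chow and Yu [CY] recently proved Velani's conjecture, and its analogue in every dimension when $b\geq3$ is a prime not dividing $a$. They pose as open problems the removal of primality, the removal of monotonicity, and the central limit theorem. The next two theorems settle these problems on the circle, and prove Baker's conjecture.

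**Theorem 3.** *Let $I_1,I_2,\ldots\subset\mathbb T$ be arbitrary arcs, and put $\Psi_N=\sum_{n\le N}|I_n|$. If $\Psi_N$ is bounded, then for $\mu$-almost every $x$ we have $a^nx\in I_n$ only finitely often. Otherwise, for $\mu$-almost every $x$,*
$$\#\{n\le N:a^nx\in I_n\}\sim\Psi_N .$$

**Theorem 4.** *Let $f\in C^1(\mathbb T)$ be real with $\int f\,dx=0$, and put $S_Nf(x)=\sum_{n<N}f(a^nx)$. Under $\mu$, the variables $N^{-1/2}S_Nf$ converge in law to the centred Gaussian of variance $\sigma_f^2=\lim N^{-1}\int_{\mathbb T}(S_Nf)^2dx$.*

### 1.3 Method

We use the key idea of Bénard and Varjú [BV]. They turn a failure of mixing into a unit equation whose coefficients are small but unknown. They then apply the subspace theorem uniformly in those coefficients, following Evertse [Ev].

Here, sparse expansions of both $x$ and $a^Dx$ produce such an equation, with blocks of digits as its coefficients. The uniformity lets us use the equation at every position in the expansion and at every scale. This gives Proposition 6, which we iterate over scales.

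The subspace theorem has been used before to exclude long runs and repetitions in a single power [DS, Bu2]. The observation that well-separated blocks of digits evolve independently under multiplication by $a$ is exploited in [CY].

## 2. Preliminaries

In Sections 2–5, $K$ is a number field with ring of integers $\mathcal O$, and $\alpha\in\mathcal O\setminus\{0\}$ is multiplicatively independent of $b$. Constants may depend on $K,\alpha,b$. For powers of an integer, take $K=\mathbb Q$ and $\alpha=a$.

For $c\in\mathcal O$, let $\operatorname{size}(c)=\log_b\max_\sigma|\sigma(c)|$, where $\sigma$ runs over the complex embeddings of $K$. Let $\operatorname{ht}$ be the absolute logarithmic Weil height, with logarithms to base $b$. Then $0\le\operatorname{ht}(c)\le\operatorname{size}(c)$ for $c\neq0$.

The function $(s,t)\mapsto\operatorname{ht}(\alpha^sb^t)$ extends to a seminorm on $\mathbb R^2$. By Northcott's theorem and multiplicative independence, its balls contain finitely many integer points. It is therefore a norm, and there is $\kappa>0$ with
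$$\operatorname{ht}(\alpha^sb^t)\ge\kappa\max(|s|,|t|)\qquad(s,t\in\mathbb Z).\tag{1}$$

A vanishing sum of non-zero terms is *irreducible* if no proper non-empty subsum vanishes. Every vanishing sum of non-zero terms splits into irreducible ones.

**Lemma 5.** *For every $m\geq2$ there is $C_m$ with the following property. Suppose $\gamma_1v_1+\dots+\gamma_mv_m=0$ is irreducible, where $\gamma_i\in\mathcal O\setminus\{0\}$ and $v_i\in\alpha^{\mathbb Z}b^{\mathbb Z}$. Then for all $i,j$,*
$$\operatorname{ht}(v_i/v_j)\le3\sum_{l=1}^m\operatorname{size}(\gamma_l)+C_m .$$

*Proof.* Let $S$ consist of the infinite places and the places dividing $\alpha b$. Normalise the absolute values so that $H(\mathbf z)=\prod_v\max_l|z_l|_v$ is the absolute projective height.

Evertse's theorem [Ev, Theorem 1], with exponent $1/2$, states that only finitely many projective points have $S$-integer coordinates $z_l$ that form an irreducible vanishing sum and satisfy
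$$\prod_l\prod_{v\in S}|z_l|_v\le H(\mathbf z)^{1/2}.$$
For $z_l=\gamma_lv_l$, the left side is at most $b^{\Sigma}$, where $\Sigma=\sum_l\operatorname{size}(\gamma_l)$. Hence $\log_bH(\mathbf z)\le2\Sigma+C_m$. Finally, $\operatorname{ht}(v_i/v_j)\le\log_bH(\mathbf z)+\operatorname{ht}(\gamma_i)+\operatorname{ht}(\gamma_j)$. ∎

This is the $S$-unit counterpart of [BV, Theorem 3.1].

**Definition.** For $x\in\mathcal O\setminus\{0\}$ and real $L\ge1$, let $w_L(x)$ be the least $k$ for which
$$qx=c_1b^{e_1}+\dots+c_kb^{e_k},$$
with distinct $e_i\in\mathbb Z$ and non-zero $q,c_i\in\mathcal O$ of size at most $L$. If there is no such representation, put $w_L(x)=\infty$.

Roughly, $w_L(x)$ counts the non-zero blocks of $L$ digits in a small multiple of $x$. It has three simple properties.

**(W1)** We have $w_L(x)\ge1$, and $w_L(x)$ is non-increasing in $L$. It is finite once $L$ is large in terms of $K$: expand in base $b$ the coordinates of $x$ in an integral basis.

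**(W2)** For $x\in\mathbb Z\setminus\{0\}$ we have $w_1(x)\le\Delta_b(x)$, since $(b-1)|x|=\sum_i(d_{i-1}-d_i)b^i$.

**(W3)** Suppose $qx=g_1x_1+\dots+g_dx_d\neq0$, where $q,g_i\in\mathcal O$ have size at most $L$, and each $x_i$ is zero or has $w_1(x_i)\le k$. Then $w_{L+2d}(x)\le dk$. To see this, multiply by the multipliers of the $x_i$, substitute their representations, and collect equal powers of $b$.

## 3. The main inequality

**Proposition 6.** *There are constants $\theta\in(0,1]$ and $B\ge1$ with the following property. For each integer $R\ge1$ there is $D_0(R)$ such that, for all integers $D\ge D_0(R)$ and all $x\in\mathcal O\setminus\{0\}$,*
$$w_{D/R}(x)+w_{D/R}(\alpha^Dx)\ \ge\ \theta R\,w_{BD}(x).$$

It is essential that $\theta$ and $B$ do not depend on $R$, and that $D_0$ does not depend on $x$.

*Proof.* Put
$$\lambda=\max(1,\operatorname{size}\alpha),\quad \theta=\min(1,\kappa/12),\quad M=\lceil37\lambda/\kappa\rceil,\quad B=2M+2.$$
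Let $D$ be large in terms of $R$, and put $L=D/R$. Take representations
$$qx=\sum_{i=1}^kc_ib^{e_i},\qquad q'\alpha^Dx=\sum_{j=1}^{k'}c'_jb^{e'_j}$$
with $k=w_L(x)$ and $k'=w_L(\alpha^Dx)$. By minimality, no non-empty subsum of the first representation vanishes. Eliminating $x$ gives
$$\sum_i(q'c_i)\,\alpha^Db^{e_i}-\sum_j(qc'_j)\,b^{e'_j}=0.\tag{2}$$

Call the exponent $e_i$ or $e_j'$ the *position* of a term. Each position carries at most two terms. The bracketed coefficients have size at most $2L$. So a term at position $e$ is $b^e$ times an element of $\mathcal O$ of size at most $3\lambda D$.

**Claim.** *For every $i$, at least $\theta R$ terms of (2) have their position in the window $[e_i-MD,\,e_i+MD]$.*

Suppose not. Dividing (2) by $b^{e_i}$, we may assume $e_i=0$. Write the sum of the terms above the window as $\gamma_+b^{MD}$, and the sum of those below it as $\gamma_-b^{-MD}$.

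Clearly $\gamma_+\in\mathcal O$. By (2), $-\gamma_+b^{MD}$ is also the sum of the terms at positions $\le MD$. Summing a geometric series shows that all conjugates of $\gamma_+$ have modulus at most $4b^{3\lambda D}$.

The same bound holds for $\gamma_-$ directly from its definition. Moreover $\gamma_-\in\mathcal O$, because $-\gamma_-b^{-MD}$ is the sum of the terms at positions $\ge-MD$. Thus both $\gamma_\pm$ are integral and have size at most $5\lambda D$.

The terms in the window, together with those of $\gamma_\pm b^{\pm MD}$ that are non-zero, form a vanishing sum of at most $R+2$ terms. Take an irreducible vanishing subsum containing $(q'c_i)\alpha^D$. The sizes of the coefficients in the window add up to at most $2L\cdot\theta R=2\theta D$. Put $C=\max_{m\le R+2}C_m$.

If the subsum contains one of the terms $\gamma_\pm b^{\pm MD}$, then (1) and Lemma 5 give
$$37\lambda D\le\kappa MD\le\operatorname{ht}(\alpha^Db^{\mp MD})\le3(2\theta D+10\lambda D)+C\le36\lambda D+C.$$
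This is impossible for large $D$.

Otherwise the subsum consists of terms in the window. They cannot all come from the first sum in (2), so one of them is $-(qc'_j)b^{e'_j}$. Then
$$\kappa D\le\operatorname{ht}(\alpha^Db^{-e'_j})\le6\theta D+C\le\kappa D/2+C.$$
This is again impossible for large $D$, and the claim follows.

Now let $f_1=\min_i e_i$. Let $f_{s+1}$ be the least $e_i$ exceeding $f_s+2MD$, as long as one exists. This gives $f_1<\dots<f_t$ with disjoint windows. By the claim, $k+k'\ge\theta Rt$.

In the representation of $qx$, collect the terms with $e_i\in[f_s,f_s+2MD]$ into a single multiple of $b^{f_s}$. Its coefficient has size at most $L+2MD+1\le BD$. Hence $w_{BD}(x)\le t$, which proves the proposition. ∎

## 4. Induction on scales

**Proposition 7.** *Let $y\in\mathcal O\setminus\{0\}$, $L,k\ge1$ and $N\ge2$. The set*
$$A=\{0\le n<N:w_L(y\alpha^n)\le k\}$$
*can be covered by $\Phi(k,N)$ intervals of length $L$, where $\Phi$ is independent of $y$ and $L$ and satisfies*
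$$\text{(a)}\ \ \Phi(k,N)\ll_\varepsilon kN^\varepsilon,\qquad\qquad\text{(b)}\ \ \Phi(k,N)\le(C\log N)^{1+\log_2k}.$$

*Proof.* We may assume that $D_0$ is non-decreasing. For an interval $I$ of non-negative integers with $|I|$ elements, put
$$W(I)=\min_{n\in I}w_{B|I|}(y\alpha^n).$$
By (W1), $W(J)\ge W(I)\ge1$ whenever $J\subset I$.

Let $r\geq1$ be an integer. Suppose $J,J'\subset I$ have the same length $\ell\ge D_0(r)$ and lie at distance at least $Br\ell$ from each other. Then
$$W(J)+W(J')\ge\theta r\,W(I).\tag{3}$$
Indeed, let $n<n'$ attain the two minima, and put $D=n'-n$. Then $D/r\ge B\ell$ and $D\le|I|$. So (3) follows from (W1) and Proposition 6 with $x=y\alpha^n$.

In proving (a) or (b), we may assume that $L$ is an integer exceeding any given constant. Increasing $L$ by a bounded factor enlarges $A$ and costs only a bounded factor in the covering number.

*(a)* Fix an integer $R\ge2$, to be chosen in terms of $\varepsilon$, and assume $L\ge D_0(R)$. Choose $p$ with $N\le R^p\le RN$. Divide $[0,R^pL)$ repeatedly into $R$ equal parts. This produces a tree whose leaves have length $L$.

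Let $I$ be a node that is not a leaf, and let $J_*$ be a child of $I$ with least $W$. Let $J$ be a child $d$ places away from $J_*$. If $r=\lfloor(d-1)/B\rfloor\ge1$, then (3) gives $2W(J)\ge\theta rW(I)$. In all cases $W(J)\ge W(I)$. Hence
$$W(J)\ge\theta_1(d+1)W(I),$$
where $\theta_1>0$ depends only on $\theta$ and $B$. Each value of $d$ occurs at most twice, so
$$\sum_{J\text{ child of }I}\frac1{W(J)}\le\frac{2(1+\log R)}{\theta_1}\cdot\frac1{W(I)}.$$

Choose $R$ so that $2(1+\log R)/\theta_1\le R^\varepsilon$. Iterating from the root gives
$$\sum_{J\text{ leaf}}\frac1{W(J)}\le R^{p\varepsilon}\le(RN)^\varepsilon .$$
Every leaf meeting $A$ has $W(J)\le k$. So at most $k(RN)^\varepsilon$ leaves meet $A$.

*(b)* Use the binary tree instead. Put $r=\lceil4/\theta\rceil$ and assume $L\ge D_0(r)$. Given a node $I$, call a node $J\subseteq I$ *light* if $W(J)<2W(I)$. By (3), two light nodes of length $\ell$ are at distance less than $Br\ell$. So there are $O(1)$ light nodes on each level, and $O(\log N)$ in all.

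Every leaf in $I$ is either light or contained in a non-light child of a light node. Let $F(m)$ be the maximum, over all nodes $I$, of the number of leaves $J\subseteq I$ with $W(J)<2^mW(I)$. Then $F(0)=0$ and
$$F(m)\ll(1+F(m-1))\log N.$$
Thus $F(m)\le(C\log N)^m$. Take $m=\lfloor\log_2k\rfloor+1$. ∎

With $L=1$ and (W2), part (a) already proves Theorem 1 for $u_n=ya^n$.

We will use the following counting device three times.

**Lemma 8.** *Let $N\ge2$ be a power of two, and let $A\subset[0,N)^j\cap\mathbb Z^j$. Label each dyadic subcube of $[0,N)^j$ rich or poor, with all unit cubes poor. Suppose there are at most $X$ rich cubes of each side length, and each poor cube contains at most $Y$ points of $A$. Then $\#A\ll_j(1+X\log N)Y$.*

*Proof.* The largest poor cube containing a given point is either the whole cube or a child of a rich cube. ∎

When applying this lemma, we round $N$ up to a power of two without comment.

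## 5. Proof of Theorem 1

Let $d=\deg P$, let $K$ be the splitting field of $P$, and let $\alpha$ be a root multiplicatively independent of $b$. Let polynomials act on sequences, with $X$ acting as the shift. Put $G=P/(X-\alpha)\in\mathcal O[X]$.

Since $(X-\alpha)Gu=0$, we have $(Gu)_n=y\alpha^n$ for some $y\in\mathcal O$. Here $y\ne0$, because the minimal polynomial of a sequence does not change under field extension.

Schmidt [Sc] proved that a non-zero non-degenerate recurrence of order at most $d$ has at most $Z$ zeros, where $Z\ge1$ depends only on $d$. Let $A$ be the set counted in Theorem 1. Call a dyadic interval $[m,m+\ell)$ *rich* if it contains more than $Z$ points of $A$.

For a rich interval, the monomials $X^t$ with $0\le t<\ell$ and $m+t\in A$ span $\mathbb Q[X]/(P)$. Otherwise a non-zero linear functional $\varphi$ would vanish on them, and the recurrence $t\mapsto\varphi(X^t)$ would have more than $Z$ zeros.

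Choose a basis $X^{t_1},\dots,X^{t_d}$ among these monomials. Their coordinates in the basis $1,X,\dots,X^{d-1}$ are integers of size $O(\ell)$. By Cramer's rule,
$$qG\equiv\sum_i g_iX^{t_i}\pmod P$$
for some $q\ne0$ and $g_i$ in $\mathcal O$, all of size $O(\ell)$. Applying this to $u$ gives
$$qy\alpha^m=\sum_ig_iu_{m+t_i}.$$
By (W2) and (W3), $w_{C\ell}(y\alpha^m)\le dk$ for some $C=C(P,b)$.

The left endpoints $m$ are multiples of $\ell$. So Proposition 7(a) shows that there are $O(kN^{\varepsilon/2})$ rich intervals of each length. Lemma 8 now gives $\#A\ll kN^\varepsilon$.

For the last assertions, take $k=2N^{1-\varepsilon}$, use the bound with exponent $\varepsilon/2$, and note that $s_b(u_n)\ll n$ for $n\geq 1$. ∎

## 6. Proof of Theorem 2

From now on $K=\mathbb Q$ and $\alpha=a$. For an integer $z\ne0$, put
$$\tau(z)=\#\{j\ge1:\|z/b^j\|\ge1/(b+1)\}.$$
Let $r_j$ be an integer nearest to $z/b^j$. Then $z=\sum_{j\ge0}(r_j-br_{j+1})b^j$, and
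$$|r_j-br_{j+1}|\le\|z/b^j\|+b\|z/b^{j+1}\|\le b.$$
The first inequality shows that at most $2\tau(z)$ of these integer coefficients are non-zero. Applying this to $gz$ gives
$$w_1(z)\le2\tau(gz)\qquad(g=1,\dots,b).\tag{4}$$

We also need a uniform variant of Furstenberg's theorem [Fu]. Its proof combines his difference-set argument with Host's theorem. Statements of this kind are studied in [KS, Sch], and we claim no novelty for it.

**Lemma 9.** *Let $U\subset\mathbb T$ be non-empty and open, and let $\delta>0$. There are positive integers $T,q,S$ with the following property. If $\|q\xi\|\ge1/(b+1)$, then for all but at most $\delta T$ integers $t\in[0,T)$ there is an integer $s\in[0,S)$ with $a^tb^s\xi\in U$.*

*Proof.* Call a non-empty closed set $Y\subset\mathbb T$ *invariant* if $bY\subset Y$. If such a set has more than $b^j$ points, then $Y-Y$ meets $(0,b^{-j}]$, and hence meets $[b^{-j-1},b^{-j}]$. So $Y$ is infinite exactly when $Y-Y$ meets $[b^{-j-1},b^{-j}]$ for every $j\ge1$.

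It follows that the family $\mathcal Y$ of infinite invariant sets is compact in the Hausdorff metric. It also contains every limit of invariant sets whose cardinalities tend to infinity. The map $Y\mapsto aY$ acts continuously on $\mathcal Y$.

Let $\mathbf P$ be a probability measure on $\mathcal Y$ invariant under this map. We show that $Y=\mathbb T$ almost surely. Let $V\subset\mathbb T$ be any non-empty open set.

*Step 1: $Y-Y=\mathbb T$ almost surely.* For $Y\in\mathcal Y$, choose $\eta_j\in[1,b]$ with $\eta_jb^{-j-1}\in Y-Y$. A limit point $\eta$ of $(\eta_j)$ satisfies $\eta b^s\in Y-Y$ for all $s\in\mathbb Z$. So $a^t(Y-Y)$ contains the $\times b$ orbit of
$$z_t=b^{\{\log_b\eta+t\log_ba\}},$$
where braces denote the fractional part.

The points of $[1,b]$ whose $\times b$ orbit misses $V$ form a closed null set. By Weyl's theorem, $z_t$ lies in this set only for a set of $t$ of density zero. Invariance of $\mathbf P$ and dominated convergence show that $Y-Y$ meets $V$ almost surely. Now let $V$ run through a countable base.

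*Step 2: $Y=\mathbb T$ almost surely.* If $Y-Y=\mathbb T$, then $Y$ meets $\gg b^{m/2}$ of the $b$-adic intervals of length $b^{-m}$. So $\times b$ has positive topological entropy on $Y$, and $Y$ supports an ergodic $\times b$-invariant measure $\rho$ of positive entropy.

Host's theorem, in the form of [HS, Theorem 1.10], states that $\rho$-almost every point is then normal in base $a$. Thus $T^{-1}\sum_{t<T}(a^t)_*\rho$ converges to Lebesgue measure.

Suppose the set of $t$ with $a^tY\cap V=\emptyset$ had positive upper density. Restrict the sum to these $t$ and pass to a subsequential limit. This gives a non-zero $\times b$-invariant measure that is dominated by Lebesgue measure and vanishes on $V$, contradicting the ergodicity of Lebesgue measure. So the set has density zero. As in Step 1, $Y=\mathbb T$ almost surely.

*Step 3: uniformity.* The closed set $\{Y\in\mathcal Y:Y\cap U=\emptyset\}$ is null for every invariant measure $\mathbf P$. Hence there is $T$ such that
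$$\#\{0\le t<T:a^tY\cap U=\emptyset\}\le\delta T\tag{5}$$
for all $Y\in\mathcal Y$. Otherwise a limit of empirical measures would give that closed set mass at least $\delta$.

Condition (5) is open in $Y$. So, for some $m$, it holds for every invariant set with more than $m$ points. Put $q=\prod_{0\le i<j\le m}(b^j-b^i)$. If $q\xi\ne0$ in $\mathbb T$, then the $\times b$ orbit closure of $\xi$ has more than $m$ points and satisfies (5).

This gives the conclusion for $\xi$ with some $S$. The same $S$ works on a neighbourhood of $\xi$. Compactness of $\{\xi:\|q\xi\|\ge1/(b+1)\}$ finishes the proof. ∎

*Proof of Theorem 2.* By prefixing a digit, we may assume that $\omega$ starts with $1$. Let it have length $r$ and represent the integer $v$. Put $U=(vb^{-r},(v+1)b^{-r})$. For a positive integer $z$, the word $\omega$ occurs in $z$ at least
$$\#\{j\in\mathbb Z:z/b^j\in U\bmod1\}-r$$
times.

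Fix $\delta>0$ and take $T,q,S$ from Lemma 9. By (4) and Proposition 7(a), all but $o(N)$ integers $n<N$ satisfy $\tau(qa^n)\ge N^{1-\varepsilon/2}$.

Fix such an $n$. Apply Lemma 9 to $\xi=a^n/b^j$ for each $j$ counted by $\tau(qa^n)$. For all but $2\delta T$ values of $t<T$, at least half of these $j$ admit $s\in[0,S)$ with $a^{n+t}/b^{j-s}\in U$. For those $t$, and for large $N$, the word $\omega$ occurs in $a^{n+t}$ at least
$$N^{1-\varepsilon/2}/(2S)-r\ge N^{1-\varepsilon}$$
times.

Every integer in $[T,N)$ equals $n+t$ for exactly $T$ pairs $(n,t)$. So the exceptional set has upper density at most $2\delta$. Since $\delta$ is arbitrary, the theorem follows. ∎

## 7. Proof of Theorem 3

Write $e(t)=e^{2\pi it}$ and $\hat\mu(z)=\int e(zx)\,d\mu(x)$. Then $\hat\mu(z)=\prod_{j\ge1}\phi(z/b^j)$, where $\phi(t)=\mathbb E\,e(t\xi_1)$.

Let $g>0$ be the difference of two digits of positive probability. Expanding $|\phi|^2$ gives $|\phi(t)|\le\exp(-c'\|gt\|^2)$ for some $c'>0$. By (4), there is $c=c(\mu)>0$ such that
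$$|\hat\mu(z)|\le\exp(-c\,w_1(z))\qquad(z\in\mathbb Z\setminus\{0\}).\tag{6}$$

Consider integers of the form
$$z=ha^n+h'a^m\ne0,\qquad 0\le m\le n,\quad h,h'\in\mathbb Z,\quad h\ne0.\tag{7}$$
Call $n\ge1$ *bad* if some such $z$ with $|h|,|h'|\le n^2$ has $w_1(z)\le(\log n)^2$. Otherwise call $n$ *good*.

**Lemma 10.** *For large $N$, the number of bad $n<N$ is at most $\exp(O((\log\log N)^2))$.*

*Proof.* Put $k=(\log N)^2$. By Proposition 7(b), $\Phi:=\Phi(2k,N)\le\exp(O((\log\log N)^2))$.

For each bad $n<N$, choose one witness $(m,h,h',z)$. Let $A$ be the set of resulting points $(n,m)$. Call a dyadic square *rich* if it contains two points of $A$ whose vectors $(ha^n,h'a^m)$ are not proportional.

Consider a rich square with lower corner $(n_0,m_0)$ and side $\ell$. The two witnesses $z$ are linearly independent forms in $a^{n_0}$ and $a^{m_0}$, with integer coefficients of size $O(\ell+\log N)$. Cramer's rule and (W3) give
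$$w_L(a^{n_0})\le2k,\qquad w_L(a^{m_0})\le2k,\qquad\text{where } L=C(\ell+\log N).$$
By Proposition 7, there are $O((\Phi\log N)^2)$ rich squares of each side length.

In a poor square meeting $A$, take the point with least first coordinate $n_1$, and let $h_1,z_1$ belong to its witness. By proportionality, every point of $A$ in the square satisfies $h\,z_1a^{n-n_1}=h_1z$. Hence $w_{C\log N}(z_1a^{n-n_1})\le k$ by (W3). By Proposition 7, the square contains $O(\Phi\log N)$ points of $A$. Now apply Lemma 8. ∎

Put $T_n=n^2$ for good $n$, and $T_n=\exp(\sqrt{\log n})$ for bad $n$. Summing over dyadic ranges, Lemma 10 gives
$$\sum_n 1/T_n<\infty.\tag{8}$$

**Lemma 11.** *If $z$ is as in (7) and $|h|,|h'|\le T_n$, then $|\hat\mu(z)|\ll T_n^{-4}$.*

*Proof.* For good $n$ this follows from (6). For bad $n$ we use Stewart's theorem in its form for digit changes ([St]; see [Bu1, Theorem 6.9]):
$$\Delta_a(v)+\Delta_b(v)\gg\frac{\log\log|v|}{\log\log\log|v|}\qquad\text{for all integers $v$ with $|v|$ large}.$$

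An integer that is a sum of $k$ terms $\pm b^e$ has $O(k)$ digit changes in base $b$, since adding or subtracting one term alters only one digit and one adjacent run of equal digits. Let $q$ be the multiplier in a representation attaining $w_1(z)$. Then $\Delta_b(qz)\ll w_1(z)$. In the same way, $\Delta_a(qz)\ll1+\log T_n$.

Also $|z|\ge a^n/(2T_n)$. Indeed, $z$ is a non-zero multiple of $a^m$, and if $a^m<a^n/(2T_n)$ then $|z|\ge a^n/2$.

Stewart's theorem now gives $w_1(z)\gg\log n/\log\log n$ for large $n$. The lemma follows from (6). ∎

*Proof of Theorem 3.* Put $p_n=|I_n|$ and $E_n=\{x:a^nx\in I_n\}$. Selberg's construction [Mo, Chapter 1] gives trigonometric polynomials $f_n^-\le1_{I_n}\le f_n^+$ of degree at most $T_n$, whose integrals are within $1/T_n$ of $p_n$. Consequently $|\hat f_n^\pm(h)|\le2/|h|$ for $h\ne0$. Also $|\hat f_n^+(h)|\le p_n'$, where $p_n'=p_n+1/T_n$.

Lemma 11 with $h'=0$ gives
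$$\int f_n^\pm(a^nx)\,d\mu=p_n+O(1/T_n),\qquad\text{so}\qquad\mu(E_n)=p_n+O(1/T_n).\tag{9}$$
The convergence case follows from (8) and the Borel–Cantelli lemma.

For the divergence case, let $m<n$ be both good or both bad, so that $T_m\le T_n$. We have
$$\mu(E_m\cap E_n)\le\sum_{h,h'}\hat f_n^+(h)\,\hat f_m^+(h')\,\hat\mu(ha^n+h'a^m).$$
Split the sum into three parts.

- The terms with $h=0$ contribute $(p_n+O(1/T_n))(p_m+O(1/T_m))$, by (9).
- The terms with $h\ne0$ and non-zero frequency contribute $O(T_n^{-2})=O(1/(T_mT_n))$, by Lemma 11.
- The remaining terms have $h\ne0$ and $h'=-ha^{n-m}$. For $p,Q>0$ we have $\sum_{h\ne0}\min(p,2/(Q|h|))^2\ll p/Q$. By Cauchy–Schwarz, these terms contribute $O\big(a^{-(n-m)/2}(p'_m+p'_n)\big)$.

Sum over the indices up to $N$ in one class, good or bad, and let $\Psi$ be the corresponding sum of the $p_n$. By (8) and (9), the variable $\sum1_{E_n}$ for that class has mean $\Psi+O(1)$ and second moment at most $\Psi^2+O(\Psi+1)$.

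Adding the two classes, $R_N=\sum_{n\le N}1_{E_n}$ satisfies
$$\int(R_N-\Psi_N)^2\,d\mu\ll\Psi_N+1 .$$
Let $N_j$ be least with $\Psi_{N_j}\ge j^2$. Then $\sum_j\int(R_{N_j}/\Psi_{N_j}-1)^2d\mu<\infty$, so $R_{N_j}\sim\Psi_{N_j}$ almost surely. Since $R_N$ is monotone and $\Psi_{N_{j+1}}/\Psi_{N_j}\to1$, the theorem follows. ∎

## 8. Proof of Theorem 4

**Lemma 12.** *Let $j\ge1$ and $\varepsilon>0$. Uniformly in non-zero integers $y_1,\dots,y_j$,*
$$\sum_{\mathbf n}\big|\hat\mu(y_1a^{n_1}+\dots+y_ja^{n_j})\big|\ll_{j,\varepsilon}N^\varepsilon,$$
*where the sum is over those $\mathbf n\in[0,N)^j\cap\mathbb Z^j$ for which no non-empty subsum of $\sum y_ia^{n_i}$ vanishes.*

*Proof.* Let $A$ be the set of such $\mathbf n$ with $w_1(\sum y_ia^{n_i})\le k$. We prove by induction on $j$ that
$$\#A\ll_{j,\varepsilon} k^{j(j+1)/2}N^\varepsilon,$$
uniformly in the $y_i$. The lemma then follows from (6) with $k=(\log N)^2$. The case $j=1$ is Proposition 7(a).

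For $j\ge2$, call a dyadic cube *rich* if the vectors $(a^{n_1},\dots,a^{n_j})$ coming from its points of $A$ span $\mathbb Q^j$. Suppose a rich cube has lower corner $\mathbf m$ and side $\ell$. Cramer's rule and (W3) give $w_{C\ell}(y_ia^{m_i})\le jk$ for every $i$. So there are $O((kN^\varepsilon)^j)$ rich cubes of each side length.

In a poor cube, all points of $A$ satisfy one non-trivial relation $\sum g_ia^{n_i}=0$. The two largest terms of this relation have absolute values within a factor $j$ of each other. So the points lie on $O_j(1)$ hyperplanes of the form $n_i-n_{i'}=t$ with $t\ge0$.

On each such hyperplane, merge the two corresponding terms into $(y_ia^t+y_{i'})a^{n_{i'}}$. The new coefficient is non-zero if the hyperplane meets $A$. By induction, a poor cube contains $O(k^{j(j-1)/2}N^\varepsilon)$ points of $A$. Lemma 8 completes the induction, after renaming $\varepsilon$. ∎

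*Proof of Theorem 4.* Fix non-zero integers $h_1,\dots,h_r$. The equation $\sum h_ia^{n_i}=0$ has $O(N^{r/2})$ solutions in $[0,N)^r$. Indeed, it splits into at most $r/2$ irreducible sums, and within each of them the differences of the exponents are bounded, by Lemma 5.

First let $f$ be a trigonometric polynomial of mean zero. Expand $\int(S_Nf)^m\,d\mu$ in Fourier coefficients. The terms of total frequency zero add up to $\int(S_Nf)^m\,dx$.

In every other term, remove a maximal vanishing subsum from the frequency $\sum h_ia^{n_i}$. This subsum has $r\le m-1$ terms, possibly none, and what remains has no vanishing subsum. By the count above and Lemma 12,
$$\int(S_Nf)^m\,d\mu=\int(S_Nf)^m\,dx+O_{f,m,\varepsilon}\big(N^{(m-1)/2+\varepsilon}\big).$$

Under Lebesgue measure, $N^{-1/2}S_Nf$ converges in law to the centred Gaussian of variance $\sigma_f^2$, by the classical theorem of Fortet and Kac [Fo, Ka]. Each of its moments is bounded in $N$ by the count above, so the moments converge to the Gaussian moments. The same is therefore true under $\mu$. The method of moments proves the theorem for trigonometric polynomials.

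For the general case, Lemma 12 with $j=2$ gives
$$\int\Big|\sum_{n<N}e(ha^nx)\Big|^2d\mu\ll N$$
uniformly in $h\ne0$. Hence every continuous $g$ of mean zero with absolutely convergent Fourier series satisfies
$$\|N^{-1/2}S_Ng\|_{L^2(\mu)}\ll\sum_h|\hat g(h)|.$$
The same estimate holds for Lebesgue measure.

A $C^1$ function $f$ has an absolutely convergent Fourier series. Let $f_H$ be its truncations. As $H\to\infty$, the variables $N^{-1/2}S_N(f-f_H)$ tend to zero in $L^2(\mu)$ uniformly in $N$, and $\sigma_{f_H}\to\sigma_f$. The theorem follows. ∎
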